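\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm, enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{{\mathbb F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\Modr}{\mathrm{Mod}\text{-}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Add}{\operatorname{Add}}
\newcommand{\Prod}{\operatorname{Prod}}
\newcommand{\Der}[1]{\mathbf{D}({#1})}
\newcommand{\ilim}{\varprojlim\nolimits}

\begin{document}

\title{Perfect cotorsion pairs and Enochs' conjecture}
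\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Assume that there is a strongly compact cardinal and that the
measurable cardinals form a set. We construct a perfect hereditary
cotorsion pair whose left-hand class is not closed under direct
limits. The construction uses a module $K$ which is not
pure-injective, although $\Ext^n(K^J,K)=0$ for all sets $J$ and all
$n>0$. We also prove that Enochs' conjecture follows from the weak
Vop\v enka principle. Consequently, Enochs' conjecture for cotorsion
pairs is independent of ZFC, relative to a supercompact cardinal.
\end{abstract}

\maketitle

\section{Introduction}

Minimal approximations of modules are usually obtained from direct
limits. Enochs proved in \cite{En} that a precovering class which is
closed under direct limits is covering. The converse statement, that
every covering class is closed under direct limits, is known as
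\textsl{Enochs' conjecture}. Its central case concerns cotorsion pairs,
since these supply most of the approximations used in homological
algebra. A cotorsion pair $(\cA,\cB)$ is \textsl{perfect} if every
module has an $\cA$-cover and a $\cB$-envelope, \textsl{closed} if $\cA$
is closed under direct limits, and \textsl{hereditary} if $\cA$ is closed
under kernels of epimorphisms. Complete closed cotorsion pairs are
perfect, \cite[Chapter 5]{GT}, and the question is whether every perfect
cotorsion pair is closed.

Angeleri H\"ugel, \v Saroch and Trlifaj gave a positive answer when
$\cB$ is closed under direct limits, \cite{AST}. Bazzoni and \v Saroch
did so for cotorsion pairs generated by $\aleph_n$-presented modules
($n$ fixed) and, under a hypothesis which follows from $V=L$, for all
cotorsion pairs generated by a set, \cite{BS}. See \cite{Sa} for the
classes $\Add(M)$. Recently Zhang constructed a covering class which is
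not closed under direct limits, assuming that there are no measurable
cardinals, \cite{Zh}. To our knowledge, the question for cotorsion pairs
remained open.

We will show that it can have a negative answer. In this note a cardinal
$\kappa$ is \textsl{measurable} if it is uncountable and carries a
non-principal $\kappa$-complete ultrafilter. It is \textsl{strongly
compact} if it is uncountable and every $\kappa$-complete filter extends
to a $\kappa$-complete ultrafilter. We use the hypothesis
\begin{enumerate}
\item[(S)] there is a strongly compact cardinal, and the measurable
cardinals form a set.
\end{enumerate}

\begin{theorem}\label{main} $(\mathrm{S})$
There exist a unital ring $A$ and a perfect hereditary cotorsion pair
$(\cA,\cB)$ in $\Modr A$ such that $\cA$ is not closed under direct limits
of countable chains.
\end{theorem}

The proof is based on a study of direct products. Restrictions on
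measurable cardinals are a classical way to control homomorphisms out of
a product. For instance, Breaz used them in \cite{Br} to show that
$\Add(M)\subseteq\Prod(M)$ forces $M$ to be $\Sigma$-pure injective. We
have to control all the groups $\Ext^n(K^J,K)$ as well, for a suitable
module $K$, and this is the role of the strongly compact cardinal
(Theorem \ref{products}).

Our second result goes in the opposite direction. The \textsl{weak
Vop\v enka principle} (WVP) states that the opposite of the ordered class
of ordinals has no full embedding into the category of graphs,
\cite[Chapter 6]{AR}. By a theorem of Wilson, \cite{Wi}, it is equivalent
to the following statement, called ``Ord is Woodin'': for every class
$\cK$ there is a cardinal $\kappa$ such that for every ordinal $\lambda$
there is an elementary embedding $j:V\to M$ into a transitive class, with
critical point $\kappa$, for which
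\begin{equation}\label{woodin}
j(\kappa)>\lambda,\qquad V_\lambda\subseteq M,\qquad
j(\cK)\cap V_\lambda=\cK\cap V_\lambda .
\end{equation}
Statements about classes can be read either in G\"odel--Bernays set
theory or as schemes in ZFC.

\begin{theorem}\label{WVP} $(\mathrm{WVP})$
Every covering class of modules, over any unital ring, is closed under
direct limits.
\end{theorem}

In particular, if a Woodin cardinal is consistent then no counterexample
to Enochs' conjecture can be constructed in ZFC. This possibility was
raised in \cite{Zh}. The two theorems together give:

\begin{corollary}\label{indep}
If the existence of a supercompact cardinal is consistent with ZFC, then
each of the following statements is independent of ZFC:
\begin{enumerate}[{\rm (1)}]
\item every perfect cotorsion pair of modules is closed;
\item every perfect hereditary cotorsion pair of modules is closed.
\end{enumerate}
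\end{corollary}

\section{The proofs}

Modules are right modules, and classes of modules are closed under
isomorphisms. For a class $\cC$, we denote by $\cC^\perp$ and
${}^\perp\cC$ its right and left $\Ext^1$-orthogonal classes. A
\textsl{$\cC$-precover} is a homomorphism $g:D\to X$ with $D\in\cC$ through
which all homomorphisms from members of $\cC$ to $X$ factor. It is a
\textsl{$\cC$-cover} if, in addition, every endomorphism $a$ of $D$ with
$ga=g$ is invertible. Envelopes are defined dually. Covers are unique up
to isomorphism, finite direct sums of covers are covers, and covering
classes are closed under direct sums and direct summands. These facts
can be found in \cite{GT} and \cite{Xu}. We write $\F$ for the field with
two elements.

We will use the following properties of derived inverse limits over a
directed set $\Pi$, see \cite[\S\S 1 and 4]{Je}:
\begin{enumerate}[(L1)]
\item if $(P_\pi)$ is a direct system of projective modules then
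$\Ext^n(\varinjlim P_\pi,K)\cong\ilim^n\Hom(P_\pi,K)$;
\item restriction to a cofinal subset does not change $\ilim^n$;
\item if $N$ is a system over $\Pi\times\Pi$ and
$\ilim^q_\pi N(\sigma,\pi)=0$ for all $\sigma$ and all $q>0$, then
$\ilim^nN\cong\ilim^n_\sigma\bigl(\ilim_\pi N(\sigma,\pi)\bigr)$.
\end{enumerate}
An inverse system is \textsl{acyclic} if $\ilim^n$ vanishes on it for all
$n>0$. The first lemma is a form of the usual compactness argument for
acyclicity, cf. \cite[\S 7]{Je}.

\begin{lemma}\label{acyclic}
Let $\cU$ be an ultrafilter on a directed set $\Pi$ which contains all the
sets $\{\pi'\mid\pi'\geq\pi\}$, and denote by $S^*$ the ultrapower
$S^\Pi/\cU$ of a set $S$. Let $(N_\pi)_{\pi\in\Pi}$ be an inverse system of
abelian groups. If the diagonal homomorphisms $N_\pi\to N_\pi^*$ have
additive left inverses $\ell_\pi$ which commute with the transition maps,
then $(N_\pi)$ is acyclic.
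\end{lemma}

\begin{proof}
The derived limits are the cohomology groups of the complex whose
$n$-cochains are the families $c(\pi_0,\dots,\pi_n)\in N_{\pi_0}$, where
$\pi_0\leq\dots\leq\pi_n$. The differential $\partial$ is the alternating
sum of the faces. For a cocycle $c$ of degree $n>0$ put
$$b(\pi_0,\dots,\pi_{n-1})=
\ell_{\pi_0}\bigl[\pi\mapsto c(\pi_0,\dots,\pi_{n-1},\pi)\bigr].$$
Applying $\ell_{\pi_0}$ to the equalities
$\partial c(\pi_0,\dots,\pi_n,\pi)=0$, $\pi\geq\pi_n$, we get
$\partial b+(-1)^{n+1}c=0$.
\end{proof}

The next theorem is our main tool. Part (a) is a version of classical
results of \L o\'s and Isbell, see \cite[Chapter III]{EM} and \cite{Is}. The
new point is (b).

\begin{theorem}\label{products}
Let $\kappa$ be a strongly compact cardinal, and let
$\lambda=\lambda^{<\kappa}\geq\kappa$ be a cardinal above which there are no
measurable cardinals. Let $K=\F^{(\lambda)}$, regarded as a right module over
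the ring $R$ of its $\F$-linear endomorphisms. Then for every set $J$:
\begin{enumerate}[{\rm (a)}]
\item the canonical projections form an $\F$-basis of $\Hom_R(K^J,K)$;
\item $\Ext_R^n(K^J,K)=0$ for all $n>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Evaluation on a basis of $K$ gives an isomorphism $R\cong K^\lambda$ of right
$R$-modules. Since $\Hom_R(R,K)\cong K$, it follows that for
$|J|\leq\lambda$ the module $K^J$ is projective and (a) is true.

For arbitrary $J$, let $\Pi$ be the set of partitions of $J$ into at most
$\lambda$ blocks. We write $\pi\leq\pi'$ if $\pi'$ refines $\pi$, and
$\sigma\vee\pi$ for the coarsest common refinement. As
$\lambda^{<\kappa}=\lambda$, every subset of $\Pi$ of cardinality less than
$\kappa$ has an upper bound. So the sets $\{\pi'\mid\pi'\geq\pi\}$ generate a
$\kappa$-complete filter, which we extend to a countably complete
ultrafilter $\cU$.

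Since $|K|=\lambda$, the module $K^J$ is the directed union of the projective
submodules $K^\pi$ of functions which are constant on the blocks of $\pi$.
By (L1),
\begin{equation}\label{ext-lim}
\Ext^n_R(K^J,K)\cong\ilim^n_\pi\,\F^{(\pi)},
\end{equation}
where the transition maps send a block to the block containing it.

We need two observations on the functor $S\mapsto\F^{(S)}$. First, the natural
map $\F^{(S^*)}\to(\F^{(S)})^*$ is an isomorphism. Indeed, by countable
completeness, in any family of elements of $\F^{(S)}$ indexed by $\Pi$ the size
of the support is constant on a member of $\cU$. Second, for every inverse
system of sets $(S_\pi)_{\pi\in\Pi}$ we have
\begin{equation}\label{lim-free}
\ilim\,\F^{(S_\pi)}=\F^{(\varprojlim S_\pi)}.
\end{equation}
To see this, let $(x_\pi)$ be a compatible family. The size of the support of
$x_\pi$ is non-decreasing in $\pi$. It is bounded, because countable subsets of
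$\Pi$ have upper bounds. Above an index at which it is maximal, the transition
maps are bijections between the supports, and \eqref{lim-free} follows.

Let $\upsilon\pi$ be the set of countably complete ultrafilters of the
Boolean algebra of all unions of blocks of $\pi$, and let $\upsilon J$ be the
set of countably complete ultrafilters on $J$. Principal ultrafilters are
included. The sets
$$S(\sigma,\pi)=\{p\in\upsilon(\sigma\vee\pi)\mid
p\text{ contains a block of }\sigma\}$$
form, under restriction, an inverse system over $\Pi\times\Pi$. The diagonal is
cofinal in $\Pi\times\Pi$, and $S(\pi,\pi)$ is identified with $\pi$. By
\eqref{ext-lim} and (L2), we have to compute the derived limits of
$N(\sigma,\pi)=\F^{(S(\sigma,\pi))}$. We do this one variable at a time.

Fix $\sigma$. A family $(p_\rho)_{\rho\in\Pi}$ in $\upsilon(\sigma\vee\pi)$
has the limit
$$\bigl\{B\mid\{\rho\mid B\in p_\rho\}\in\cU\bigr\}\in\upsilon(\sigma\vee\pi).$$
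This defines a retraction
$\upsilon(\sigma\vee\pi)^*\to\upsilon(\sigma\vee\pi)$ which is natural in
$\pi$. By the first observation and Lemma \ref{acyclic}, the system
$\bigl(\F^{(\upsilon(\sigma\vee\pi))}\bigr)_\pi$ is acyclic. Its transition
maps preserve both $S(\sigma,\pi)$ and its complement. Hence $N(\sigma,-)$ is a
direct summand of this system, so it is acyclic too. Any countable family of
subsets of $J$ consists of unions of blocks of a single $\pi\in\Pi$. Therefore
$\ilim_\pi\upsilon(\sigma\vee\pi)=\upsilon J$, and \eqref{lim-free} gives
$$\ilim_\pi N(\sigma,\pi)=\F^{(O_\sigma)},\qquad
O_\sigma=\{p\in\upsilon J\mid p\text{ contains a block of }\sigma\}.$$
By (L3) we obtain $\Ext_R^n(K^J,K)\cong\ilim^n_\sigma\,\F^{(O_\sigma)}$.

The transition maps between the sets $O_\sigma$ are inclusions. Define
$\ell_\sigma:\F^{(O_\sigma^*)}\to\F^{(O_\sigma)}$ by fixing the elements of
$O_\sigma$ and sending the elements of $O_\sigma^*\setminus O_\sigma$ to $0$.
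For $\sigma'\geq\sigma$ we have $O_{\sigma'}^*\cap O_\sigma=O_{\sigma'}$, so
these maps commute with the inclusions. Lemma \ref{acyclic} now gives (b).

Finally, $\Hom_R(K^J,K)$ has the basis $\bigcap_\sigma O_\sigma$, which is the
set of $\lambda^+$-complete ultrafilters on $J$. Since no cardinal above
$\lambda$ is measurable, all these ultrafilters are principal. They correspond
to the canonical projections, and (a) is proved.
\end{proof}

In order to obtain a hereditary cotorsion pair we change the ring.

\begin{lemma}\label{change}
Let $R$ and $K$ be as in Theorem \ref{products}. There is a homomorphism of
unital $\F$-algebras $A\to R$ such that {\rm (a)} and {\rm (b)} remain true for
$K$ as an $A$-module, and moreover
\begin{enumerate}
\item[{\rm (c)}] $\Ext^n_A(E,K)=0$ for all injective $A$-modules $E$ and all
$n\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda=\bigoplus_{n\geq0}(Re_n\oplus Rd_n)$, where the symbols $e_n,d_n$
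commute with $R$ and their only non-zero products are
$$e_ne_n=e_n,\qquad e_{n+1}d_n=d_n=d_ne_n.$$
Let $A=\F\oplus\Lambda$ be obtained by adjoining a unit. The map $A\to R$ sends
$re_0$ to $r$ and kills the other summands of $\Lambda$. Since
$Ae_n=Re_n\oplus Rd_n$, right multiplication by the elements $d_n$ gives an
exact sequence of $A$-$R$-bimodules
$$\cdots\to Ae_2\to Ae_1\to Ae_0\to R\to0,$$
which is a projective resolution of the left $A$-module $R$. So for every right
$A$-module $X$ the object $X\otimes_A^{\mathbf L}R$ is the complex
$Xe_\bullet=(\cdots\to Xe_1\to Xe_0\to0)$, and
$$\Ext_A^n(X,K)\cong\Hom_{\Der R}(Xe_\bullet,K[n]).$$
For $X=K^J$ this complex is $K^J$ in degree zero, which gives (a) and (b).

Suppose that $X$ is injective and $x\in Xe_n$ is a cycle. Then $d_na\mapsto xa$
is a well defined homomorphism $d_nA\to X$. It extends to $A$, so $x=yd_n$ for
some $y\in Xe_{n+1}$. Thus $Xe_\bullet$ is exact, and (c) follows.
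\end{proof}

We can now construct the approximations. The covers are obtained from universal
extensions, as in Bongartz's lemma.

\begin{proposition}\label{perfect}
Let $A$ be an $\F$-algebra and let $K$ be an $A$-module which satisfies
{\rm (a)}, {\rm (b)} and {\rm (c)}. Put
$$\cA=\{X\mid\Ext^n_A(X,K)=0\text{ for all }n>0\},\qquad\cB=\cA^\perp.$$
Then $(\cA,\cB)$ is a perfect hereditary cotorsion pair.
\end{proposition}

\begin{proof}
Choose exact sequences $0\to K_n\to I_n\to K_{n+1}\to0$ with $K_0=K$ and $I_n$
injective, and let $\varepsilon_n\in\Ext^n(K_n,K)$ be the associated classes.
Then $\cA={}^\perp\{K_n\mid n\geq0\}$. Hence $(\cA,\cB)$ is a cotorsion pair
with $K_n\in\cB$, and it is clearly hereditary. Let
$$\cG=\{G\mid\Ext^n(G,K)=0\text{ for all }n\geq0\}\subseteq\cA.$$
This class contains the injective modules and is closed under direct sums. If it
contains two terms of a short exact sequence, it contains the third. By
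dimension shifting, a module with a left resolution by members of $\cG$ belongs
to $\cG$. Using the standard resolution of a direct limit by direct sums, we see
that $\cG$ is closed under direct limits.

We first prove the following claim. \textsl{If
$W=\prod_{m\geq0}K_m^{J_m}$, with canonical projections $p_j:W\to K_m$ for
$j\in J_m$, then the classes $p_j^*\varepsilon_n$, $j\in J_n$, form a basis of
$\Ext^n(W,K)$.} Indeed, direct products are exact and preserve injectivity. So
(c) gives isomorphisms
$$\Ext^n(K_m^{J_m},K)\cong\Ext^{n-m}(K^{J_m},K),$$
where $\Ext$ is zero in negative degrees. By (a) and (b), this group is zero for
$m\neq n$ and has the stated basis for $m=n$. The module $\prod_{m>n}K_m^{J_m}$
is an $(n+1)$-st cosyzygy, so $\Ext^n(-,K)$ vanishes on it by (c). The claim is
proved.

\smallskip

\textsl{Covers.} Let $X$ be a module. For every $n\geq0$ choose a basis $J_n$ of
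$\Ext^1(X,K_n)\cong\Ext^{n+1}(X,K)$, and put $W=\prod_nK_n^{J_n}\in\cB$. Let
$$0\to W\to D\overset{g}{\to}X\to0$$
be the extension whose pushout along $p_j$ is $j$, for every $j$. By the claim,
all connecting homomorphisms $\Ext^n(W,K)\to\Ext^{n+1}(X,K)$, $n\geq0$, are
bijective. It follows that $D\in\cA$, so $g$ is an $\cA$-precover. It also follows
that the restrictions $\Ext^n(D,K)\to\Ext^n(W,K)$ are zero for all $n\geq0$.

Consider a homomorphism $h:D\to W$. For $j\in J_n$ the class
$(p_jh|_W)^*\varepsilon_n$ is restricted from $D$, so it is zero. This means that
$p_jh|_W=0$ if $n=0$, and that $p_jh|_W$ factors through $I_{n-1}\to K_n$ if
$n>0$. Therefore
\begin{equation}\label{factor}
h|_W\text{ factors through an injective module, for every }h:D\to W.
\end{equation}

Let $S$ be the sum of a maximal independent family of non-zero injective
submodules of $W$, and let $E(S)$ be its injective envelope. Since
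$E(S)/S\in\cG$ and $W\in\cB$, the inclusion of $S$ extends to a map $E(S)\to W$.
This map is a monomorphism because $S$ is essential in $E(S)$. Write
$D=D'\oplus E(S)$. Then $g|_{D'}$ is an $\cA$-precover, and its kernel
$W'=W\cap D'$ has no non-zero injective submodule.

Let $1+h$ be an endomorphism of $D'$ with $h(D')\subseteq W'$. By \eqref{factor}
we can write $h|_{W'}=ba$, where $a:W'\to E$, $b:E\to W'$ and $E$ is injective.
The kernel of $b$ is essential in $E$, since otherwise a non-zero injective
submodule of $E$ would embed in $W'$. So $1+ab$ is the identity on an essential
submodule of $E$, and hence it is an automorphism of $E$. Then $1+ba$ is an
automorphism of $W'$. By the five lemma $1+h$ is invertible, and $g|_{D'}$ is an
$\cA$-cover.

\smallskip

\textsl{Envelopes.} This time, for every $n\geq0$ let $J_n$ be a set of
homomorphisms $j:X\to K_n$ such that the classes $j^*\varepsilon_n$ form a basis
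of $\Ext^n(X,K)$. Consider the induced monomorphism
$$\textstyle X\to B=E(X)\times\prod_nK_n^{J_n}.$$
By the claim and (c), it induces isomorphisms on all functors $\Ext^n(-,K)$. So
$B/X\in\cG$, while $B\in\cB\subseteq\cG^\perp$. We apply the following theorem of
Enochs and Xu, \cite[\S 2.2]{Xu}, \cite[Theorem 5.27]{GT}: if $\cG$ is closed
under extensions and direct limits, and $X$ embeds in a member of $\cG^\perp$
with cokernel in $\cG$, then $X$ has a $\cG^\perp$-envelope. This envelope is a
direct summand of the preenvelope $B$, so it belongs to $\cB$. Therefore it is a
$\cB$-envelope.
\end{proof}

\noindent\textsl{The proof of Theorem \ref{main}.} Let $\kappa$ be strongly
compact, and let $\theta\geq\kappa$ be an upper bound for the measurable
cardinals. Then $\lambda=2^\theta$ satisfies the hypotheses of Theorem
\ref{products}. Lemma \ref{change} and Proposition \ref{perfect} give a perfect
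hereditary cotorsion pair $(\cA,\cB)$, and $\Prod(K)\subseteq\cA$ by (b).

The module $L=K^\omega/K^{(\omega)}$ is the direct limit of the modules
$K^\omega/K^n\in\cA$, $n<\omega$. By (a), the summation map $K^{(\omega)}\to K$
does not extend to $K^\omega$. Hence $\Ext^1_A(L,K)\neq0$, and $L\notin\cA$. \qed

\medskip

We turn to Theorem \ref{WVP}, which will follow from the next proposition. Its
proof uses tree modules, which were applied to Enochs' conjecture in \cite{Sa}
and \cite{BS}. The nodes of our tree predict the values of certain
homomorphisms, in the manner of Shelah's Black Box, \cite[Chapter XIII]{EM}.

\begin{proposition}\label{extend} $(\mathrm{WVP})$
Let $\cC$ be a covering class of modules over a ring $R$. Let $T\in\cC$, let $\mu$
be a limit ordinal, and let $(p_n)_{n<\mu}$ be endomorphisms of $T$ such that
$p_mp_n=p_np_m=p_m$ for $m\leq n$. Put $\Omega=\bigcup_{n<\mu}p_n(T)$. If
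$f:C\to N$ is a $\cC$-cover, then every homomorphism $v:\Omega\to\Ker f$ extends
to a homomorphism $T\to\Ker f$.
\end{proposition}

\begin{proof}
We argue by induction on $\mu$. Write $T_n=p_n(T)$ and
$T_{<n}=\bigcup_{m<n}T_m$, with $T_{<0}=0$. Let $\iota:\Omega=T_{<\mu}\to T$ be
the inclusion.

Let $\gamma$ be an ordinal above the ranks of $R,T,\mu,(p_n),f$ and $v$. We choose
$\kappa$ as in \eqref{woodin}, for a class $\cK$ which codes all $\cC$-covers and
the ordinal $\gamma$. Then $\kappa>\gamma$, since otherwise the embeddings with
$\lambda>\gamma$ would move $\gamma$. Every module $X\in V_\kappa$ has a cover in
$V_\kappa$. Indeed, for large $\lambda$ the model $M$ contains a cover of $j(X)=X$
of rank less than $j(\kappa)$, and we apply elementarity.

\smallskip

\textsl{Step 1: the tree modules.} Let $(Y_\alpha)_{\alpha<\kappa}$ list the
modules in $V_\kappa$, each of them $\kappa$ times. For $0<\beta\leq\kappa$ put
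$Y^\beta=\prod_{\alpha<\beta}Y_\alpha$, and define a tree $Z^\beta$ as follows. A
node of level $n\leq\mu$ is a family $\nu=(\nu^i)_{i<\beta}$ of homomorphisms
$\nu^i:T_{<n}\to Y^\beta$, the level being part of the data. Its predecessor
$\nu|m$ of level $m\leq n$ is obtained by restriction.

We attach the module $T_\nu=T_n$ to every node $\nu$ of level $n<\mu$, and the
module $T_\eta=T\oplus C\oplus Y^\beta$ to every node $\eta$ of level $\mu$. These
form a diagram over $Z^\beta$. The maps between levels below $\mu$ are the
inclusions, and $T_{\eta|n}\to T_\eta$ is the restriction of
$(\iota,v,\eta^0)$. Let $X^\beta$ be the colimit of this diagram, and put
$U^\beta=(X^\beta\oplus N)^{(\omega)}$. We omit the superscript when
$\beta=\kappa$, and we identify $X$ with its first copy in $U$.

Discarding the coordinates $i\geq\beta$ and $\alpha\geq\beta$ gives a map of trees
$Z\to Z^\beta$ and a compatible map of diagrams. So we obtain homomorphisms
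$r_\beta:U\to U^\beta$. Let $g:D\to U$ be a cover and $W=\Ker g$.

\smallskip

\textsl{Step 2: $D$ is isomorphic to a direct summand of $Y$, and there is a
homomorphism $e:D^\kappa\to D$ such that}
\begin{equation}\label{limit}
g\,e\bigl((d_i)_{i<\kappa}\bigr)=x\quad\text{whenever }g(d_i)=x
\text{ for all sufficiently large }i.
\end{equation}

For $0<\beta<\kappa$ choose a cover $g_\beta:D_\beta\to U^\beta$ in $V_\kappa$, and
a map $\tilde r_\beta:D\to D_\beta$ with $g_\beta\tilde r_\beta=r_\beta g$. Take
$j:V\to M$ as in \eqref{woodin}, with $\lambda$ a limit ordinal above $\kappa$
and above the rank of $g$. For a sequence $(s_\beta)_{0<\beta<\kappa}$ we denote by
$[s_\beta]$ the $\kappa$-th term of its image under $j$.

Since $V_\lambda\subseteq M$ and $j$ fixes the elements of $V_\kappa$, we have
$[U^\beta]=U$. If we discard the coordinates $\geq\kappa$ from $j(\nu)$ or from
$j(y)$, where $\nu\in Z$ and $y\in Y$, we recover $\nu$ or $y$. Checking on the
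generators of $U$, we obtain
\begin{equation}\label{retract}
[r_\beta(x)]=x\quad\text{for all }x\in U.
\end{equation}
In $M$, both $g$ and $[g_\beta]$ are covers of $U$, the first by \eqref{woodin}
and the second by elementarity. So they are isomorphic over $U$, and we identify
them. Then $e_0((d_\beta))=[d_\beta]$ defines a homomorphism
$e_0:\prod_\beta D_\beta\to D$ with $ge_0((d_\beta))=[g_\beta(d_\beta)]$.

By \eqref{retract}, the endomorphism $a=e_0\circ(\tilde r_\beta)_\beta$ of $D$
satisfies $ga=g$, so it is invertible. Hence $D$ is a direct summand of
$\prod_\beta D_\beta$, and therefore of $Y$. The map
$e((d_i))=e_0((\tilde r_\beta(d_\beta)))$ satisfies \eqref{limit}, again by
\eqref{retract}. From now on we regard $D$ as a direct summand of $Y$, with a fixed
projection $Y\to D$.

\smallskip

\textsl{Step 3: the choice of a branch.} We first choose compatible maps
$\tau_\nu:T_\nu\to D$, for the nodes $\nu\in Z$ of level $n<\mu$, such that
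$g\tau_\nu$ is the canonical map $T_\nu\to U$. This is done by recursion on $n$. At
the root and at successor levels it is possible because $T_0\in\cC$ and $T_n$ has a
complement in $T_{n+1}$ which belongs to $\cC$. If $n$ is a limit, take any lift
$s:T_\nu\to D$. The map $\bigcup_{m<n}\tau_{\nu|m}-s|_{T_{<n}}$ has values in $W$.
By the induction hypothesis it extends to a map $T_n\to W$, and we add this
extension to $s$.

By a \textsl{closed subtree} we mean a non-empty set $E\subseteq Z$ which is closed
under predecessors, and which contains a node of limit level whenever it contains
all its proper predecessors. An example is
$$E_0=\bigl\{\nu\in Z\mid\text{all }\nu^i\text{ have values in }W,\text{ and }
\nu^0=e\circ(\nu^{1+i})_{i<\kappa}\bigr\}.$$
For a closed subtree $E\subseteq E_0$ we define homomorphisms $\pi_E:X\to X$ and
$(\theta'_E,\theta''_E):X\to N\oplus U$ on the modules $T_\nu$ as follows:
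\begin{enumerate}[(i)]
\item If $\nu\in E$ has level less than $\mu$, then $\pi_E$ is the identity and
$\theta'_E,\theta''_E$ are zero.
\item If $\nu\in E$ has level $\mu$, then $\pi_E$ is the projection of $T_\nu$ onto
$T\oplus C\oplus D$. The map $(\theta'_E,\theta''_E)$ is the projection onto
$C\oplus D$ followed by $f\oplus g$.
\item If $\nu\notin E$, let $\nu|m$ be its largest predecessor in $E$. Then $\pi_E$
is the map $T_\nu\to T_{\nu|m}$ given by $p_m$ (after projecting onto $T$, if $\nu$
has level $\mu$), and $\theta'_E,\theta''_E$ are zero.
\end{enumerate}
These rules are compatible with the diagram. For (ii) we use that $v$ has values in
$\Ker f$ and $\nu^0$ has values in $W$. We extend the three maps to $U$ by zero on
the other summands.

Fix an isomorphism $(a_1,a_2,a_3):U\oplus U\oplus N\to U$, and put
$$\varphi_E=a_1(1-\pi_E)+(1-a_2)\theta''_E-a_3\theta'_E:U\to U.$$
Note that $\varphi_E$ vanishes on $T_\nu$ if $\nu\in E$ has level less than $\mu$.

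We define a descending chain of closed subtrees $E_i$, $i\leq\kappa$, starting from
$E_0$ and taking intersections at limit ordinals. Given $E_i$, choose
$\Phi_i:D\to D$ with $g\Phi_i=\varphi_{E_i}g$, and put
$$E_{i+1}=\bigl\{\nu\in E_i\mid\nu^{1+i}|_{T_m}=\Phi_i\tau_{\nu|m}
\text{ for all $m$ less than the level of }\nu\bigr\}.$$
A node $\nu\in E_\kappa$ of level less than $\mu$ has exactly one immediate
successor $\nu'$ in $E_\kappa$. Indeed, we are forced to take
$$(\nu')^{1+i}=\Phi_i\tau_\nu,\qquad(\nu')^0=e\circ(\Phi_i\tau_\nu)_{i<\kappa}.$$
These maps extend the components of $\nu$. They have values in $W$, because
$\varphi_{E_i}$ vanishes on $T_\nu$ and \eqref{limit} holds. It follows that
$E_\kappa$ consists of a single node $\eta$ of level $\mu$ and its predecessors.

For a given node, the set of its predecessors which lie in $E_i$ is eventually
constant as $i$ tends to $\kappa$. Hence for every $x\in U$ we have
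$\varphi_{E_i}(x)=\varphi_{E_\kappa}(x)$ for all large $i$. Put
$\Phi=e\circ(\Phi_i)_{i<\kappa}:D\to D$ and
$\tau=\bigcup_{n<\mu}\tau_{\eta|n}:\Omega\to D$. By \eqref{limit} and the choice of
$\eta$,
\begin{equation}\label{fixed}
g\Phi=\varphi_{E_\kappa}g\qquad\text{and}\qquad\Phi\tau=\eta^0.
\end{equation}

\smallskip

\textsl{Step 4: comparison with a second lift.} Let $P=T\oplus C\oplus D\in\cC$, let
$t:P\subseteq T_\eta\to U$ be the canonical map, and let
$u=(\iota,v,\eta^0):\Omega\to P$. Thus $g\tau=tu$. The rules (i)--(iii) for
$\pi_{E_\kappa}$, followed by the maps $u|_{T_m}:T_{\eta|m}\to P$ where
appropriate, define a homomorphism $\rho=(\rho_T,\rho_C,\rho_D):U\to P$ such that
$$\rho t=1,\qquad\pi_{E_\kappa}=t\rho,\qquad\theta'_{E_\kappa}=f\rho_C,\qquad
\theta''_{E_\kappa}=g\rho_D.$$
Choose $\sigma=(\sigma_T,\sigma_C,\sigma_D):P\to D$ with $g\sigma=t$. Since
$g\oplus g\oplus f$ is a cover, the isomorphism $(a_1,a_2,a_3)$ lifts to an
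isomorphism $b=(b_1,b_2,b_3):D\oplus D\oplus C\to D$. It maps
$W\oplus W\oplus\Ker f$ onto $W$. The endomorphism
$$\Psi=b_1(1-\sigma\rho g)+(1-b_2)\rho_Dg-b_3\rho_Cg$$
of $D$ satisfies $g\Psi=\varphi_{E_\kappa}g$. By \eqref{fixed}, the map
$\chi=\Psi-\Phi$ has values in $W$. Put $z=\chi\tau$. Using $\rho g\tau=u$ and
\eqref{fixed}, we find
$$z=b_1(\tau-\sigma u)-b_2\eta^0-b_3v.$$
For the endomorphism $s=(1,-\sigma_D,-\sigma_C)\,b^{-1}$ of $D$ this gives
$sz=\tau-\sigma_T\iota$. Therefore
$$(1-\chi s)z=\chi\sigma_T\iota.$$
Since $g$ is a cover and $g\chi=0$, the map $1-\chi s$ is invertible, and its inverse
preserves $W$. So $(1-\chi s)^{-1}\chi\sigma_T:T\to W$ extends $z$. As $-v$ is the
third component of $b^{-1}z$, the map $v$ extends to a homomorphism $T\to\Ker f$.
\end{proof}

\noindent\textsl{The proof of Theorem \ref{WVP}.} Let $\cC$ be a covering class. By
\cite[Corollary 1.7]{AR} it is enough to consider the direct limit $L$ of a system
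$(C_n,\ c_{nm}:C_m\to C_n)$ in $\cC$ which is indexed by a limit ordinal $\mu$. Put
$T=\bigoplus_{n<\mu}C_n\in\cC$. For $x\in C_m$ define $p_n(x)=x-c_{nm}(x)$ if $m<n$,
and $p_n(x)=0$ otherwise. Then $p_mp_n=p_np_m=p_m$ for $m\leq n$, and
$\Omega=\bigcup_np_n(T)$ is the kernel of the canonical epimorphism $q:T\to L$.

Let $f:C\to L$ be a cover, and choose $s:T\to C$ with $fs=q$. By Proposition
\ref{extend}, $s|_\Omega$ extends to a map $s':T\to\Ker f$. Then $s-s'$ induces a
right inverse of $f$, so $L\in\cC$. \qed

\medskip

\noindent\textsl{The proof of Corollary \ref{indep}.} Let $\kappa$ be supercompact.
Then $\kappa$ is both strongly compact and Woodin, see \cite[\S\S 22 and 26]{Ka}. The
model $V_\kappa$ satisfies ``Ord is Woodin'', so (1) and (2) are true in it by Theorem
\ref{WVP}.

If there is no measurable cardinal above $\kappa$, then (S) holds. Otherwise (S) holds
in $V_\delta$, where $\delta$ is the first measurable cardinal above $\kappa$. In either
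case Theorem \ref{main} gives a model in which (1) and (2) are false. \qed

\begin{remark}
The proof of Theorem \ref{products} only uses that $\kappa$-complete filters extend to
countably complete ultrafilters. We do not know whether this assumption can be removed
from Theorem \ref{main}; in particular we do not know what happens for cotorsion pairs
under $V=L$. We also do not know whether the converse of Theorem \ref{WVP} is true.
\end{remark}

Theorem \ref{products} has a consequence for purity. A module $C$ is
\textsl{cotilting} if it has finite injective dimension, $\Ext^n(C^J,C)=0$ for all $J$
and all $n>0$, and an injective cogenerator has a finite resolution by modules from
$\Prod(C)$. Bazzoni and \v S\v tov\'\i\v cek proved that cotilting modules are
pure-injective, \cite{Ba}, \cite{St}. Under (S), the first condition cannot be omitted
from their theorem.

\begin{corollary} $(\mathrm{S})$
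There is a module $C$ which is not pure-injective, such that $\Prod(C)$ contains all
injective modules and $\Ext^n(C^J,C)=0$ for all sets $J$ and all $n>0$.
\end{corollary}

\begin{proof}
Over the ring $A$ of Lemma \ref{change}, take $C=K\oplus E$, where $E$ is an injective
cogenerator. The vanishing follows from (b) and (c). The module $K$ is not
pure-injective, since the summation map $K^{(\omega)}\to K$ does not extend to
$K^\omega$.
\end{proof}

We close with an application to triangulated categories. The dual of a non-zero
compactly generated category satisfies Brown representability, but it is never well
generated, \cite[Chapter 8 and Appendix E]{Ne}. Under (S) such a category can
nevertheless be a Bousfield localization of the derived category of a ring.

\begin{corollary} $(\mathrm{S})$
There is a ring $R$ and a triangle functor $\Der R\to\Der{\F}^{\mathrm{op}}$ which has a
fully faithful right adjoint.
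\end{corollary}

\begin{proof}
Take $R$ and $K$ as in Theorem \ref{products}. The functor $\mathbf{R}\Hom_R(-,K)$ has
the right adjoint $\Hom_\F(-,K)$. Every object of $\Der\F$ has the form
$H=\bigoplus_{n\in\mathbb Z}\F^{(J_n)}[-n]$, and $\Hom_\F(H,K)$ is the complex
$\bigoplus_nK^{J_n}[n]$ with zero differential. By (a) and (b), the natural map
$H\to\mathbf{R}\Hom_R(\Hom_\F(H,K),K)$ is an isomorphism. Hence the right adjoint is
fully faithful.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} J. Ad\'amek, J. Rosick\'y, \textsl{Locally presentable and accessible
categories}, London Math. Soc. Lecture Note Ser. 189, Cambridge University Press, 1994.

\bibitem{AST} L. Angeleri H\"ugel, J. \v Saroch, J. Trlifaj, \textsl{Approximations and
Mittag-Leffler conditions: the applications}, Israel J. Math. 226 (2018), 757--780.

\bibitem{Ba} S. Bazzoni, \textsl{Cotilting modules are pure-injective}, Proc. Amer. Math.
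Soc. 131 (2003), 3665--3672.

\bibitem{BS} S. Bazzoni, J. \v Saroch, \textsl{Enochs Conjecture for cotorsion pairs and
more}, arXiv:2303.08471.

\bibitem{Br} S. Breaz, \textsl{$\Sigma$-pure injectivity and Brown representability},
arXiv:1304.0979.

\bibitem{EM} P. C. Eklof, A. H. Mekler, \textsl{Almost free modules}, revised edition,
North-Holland, 2002.

\bibitem{En} E. E. Enochs, \textsl{Injective and flat covers, envelopes and resolvents},
Israel J. Math. 39 (1981), 189--209.

\bibitem{GT} R. G\"obel, J. Trlifaj, \textsl{Approximations and endomorphism algebras of
modules}, second edition, de Gruyter, 2012.

\bibitem{Is} J. R. Isbell, \textsl{Adequate subcategories}, Illinois J. Math. 4 (1960),
541--552.

\bibitem{Je} C. U. Jensen, \textsl{Les foncteurs d\'eriv\'es de $\varprojlim$ et leurs
applications en th\'eorie des modules}, Lecture Notes in Math. 254, Springer, 1972.

\bibitem{Ka} A. Kanamori, \textsl{The higher infinite}, second edition, Springer, 2003.

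\bibitem{Ne} A. Neeman, \textsl{Triangulated categories}, Ann. of Math. Stud. 148,
Princeton University Press, 2001.

\bibitem{Sa} J. \v Saroch, \textsl{Enochs' conjecture for small precovering classes of
modules}, arXiv:2109.15016.

\bibitem{St} J. \v S\v tov\'\i\v cek, \textsl{All $n$-cotilting modules are
pure-injective}, Proc. Amer. Math. Soc. 134 (2006), 1891--1897.

\bibitem{Wi} T. M. Wilson, \textsl{The large cardinal strength of weak Vop\v enka's
principle}, J. Math. Log. 22 (2022).

\bibitem{Xu} J. Xu, \textsl{Flat covers of modules}, Lecture Notes in Math. 1634,
Springer, 1996.

\bibitem{Zh} C. Zhang, \textsl{A counterexample to Enochs' conjecture under $V=L$},
arXiv:2609.25495.

\end{thebibliography}

\end{document}
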